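\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Unstable orbits and quantum chaos in the stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
It has long been asked whether high energy states of the Bunimovich stadium can localize on its unstable closed orbits. We prove that they cannot. In every stadium, a semiclassical limit of Dirichlet eigenfunctions either lives on the bouncing ball orbits or gives positive mass to every open set in phase space.
\end{abstract}
\maketitle

A drum sounding at a very high pitch should remember how a ball bounces inside its rim. The standing waves of a region $\Omega$, which are also the states of a quantum particle confined to it, solve
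\[ (-\Delta-\lambda^2)u=0,\qquad u|_{\partial\Omega}=0,\qquad \int_\Omega|u|^2=1 . \]
If the billiard in $\Omega$ is ergodic, most of these states become uniformly distributed as $\lambda\to\infty$ \cite{Sh,GL,ZZ}. The problem is to say what the others can do.

The standard test case is the Bunimovich stadium, a rectangle with two semicircular wings. There are three natural places for an exceptional state to hide: the vertical \emph{bouncing ball} orbits of the rectangle, the unstable closed orbits along which Heller observed \emph{scars} \cite{He}, and the boundary, which in a disc carries \emph{whispering gallery} modes.

Rigorous work has centred on the first. Burq and Zworski \cite{BZ} showed that every state has a definite mass in any neighbourhood of the wings. Bounds in the wings themselves are due to Burq, Hassell and Wunsch \cite{BHW} and to Hillairet and Marzuola \cite{HM}. Hassell \cite{Ha} proved that almost every stadium has exceptional states; see also \cite{LL}. Recently Li and Zworski \cite{LZ} found states concentrating in the rectangle for almost every stadium with elliptical wings.

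Concentration on unstable orbits is singled out as an open question in \cite{BZ}. On compact negatively curved surfaces it was excluded by Anantharaman \cite{An}. Dyatlov and Jin \cite{DJ}, and then Dyatlov, Jin and Nonnenmacher \cite{DJN}, showed that on such surfaces every open set receives a definite mass. These theorems need a smooth, uniformly hyperbolic flow, and the flow in the stadium is neither. Our result is, informally, the following.

\medskip\noindent
{\bf Theorem.} {\em In any Bunimovich stadium, states which do not concentrate entirely on the bouncing ball orbits have mass bounded from below in every open set, independently of the energy.}

\medskip
Thus no sequence of states concentrates on an unstable orbit, on a Cantor set of such orbits, or on the boundary. No aspect ratio is excluded. The precise statement, in phase space, is Theorem$'$ at the end of the paper.

Here is the idea. Run a wave packet forward until it becomes macroscopic. Where it lands records one of its microscopic coordinates, and running it backward records the conjugate one. If some open set is avoided, both coordinates have distributions with gaps, which an uncertainty principle forbids. That much is the strategy of \cite{DJ}, based on \cite{BD}. We implement it without propagating operators for long times. Instead we represent the state, to within one Planck cell, by a measure on pieces of true orbits (Propositions \ref{p:step}--\ref{p:window}).

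The new difficulty is that a packet may become macroscopic while skimming along a wing, and then no gaps are seen. So at almost every moment this must happen in the future or in the past (Proposition \ref{p:free}). A count shows that there is exactly enough room for that (Proposition \ref{p:count}). The borderline case forces an arithmetic resonance, which turns out to be impossible.

Comparing quantum and classical evolution by optimal transport goes back to \cite{GP}; see also \cite{CH}. Transport with an absorbing boundary comes from \cite{FG}, and the measurement of time by expansion from \cite{Ri,DJN}. The standard semiclassical calculus \cite{Zw} is used freely.

\medskip
We fix notation. The rectangle is $R=[0,L]\times[-1,1]$, with any $L>0$. Its vertical sides are the \emph{diameters} and their endpoints are the \emph{junctions}. Put $h=1/\lambda$ and $T=\log(1/h)$. We consider a sequence of states, extended by zero, with $h\to0$ and semiclassical measure $\mu$, and pass to subsequences without comment. We write $O(h^+)$ for $O(h^c)$ with some $c>0$. The bouncing ball set is $\mathcal B=R\times\{(0,\pm1)\}$. We quote three results.
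\begin{itemize}
\item (G\'erard--Leichtnam \cite{GL}; see also \cite{MW}.) The measure $\mu$ is a probability on $\overline\Omega\times S^1$. Over $\partial\Omega$ it charges only tangent directions. It is invariant along trajectories with transversal reflections, including reflections at junctions.
\item (Bunimovich \cite{Bu}.) The billiard in $\Omega$ is ergodic.
\item (Beurling \cite[VII.A.2]{Ko}.) Let a finite complex measure on $\RR$ vanish on disjoint intervals $(a_k,b_k)$ with $0<a_k\to\infty$ and $\sum(b_k/a_k-1)^2=\infty$. If its Fourier transform vanishes on an interval, the measure is zero.
\end{itemize}

Our first step is a commutator argument in the manner of \cite{BHW}.

\begin{prop}\label{p:flux}
The function $v=h\partial_nu$ is bounded in $L^2(\partial\Omega)$. If $\mu(\mathcal B)<1$, then $\liminf\|h\partial_xu\|_{L^2(L/3<x<2L/3)}>0$.
\end{prop}
\begin{proof}
For a smooth vector field $X$, Rellich's identity reads
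\[ \int_{\partial\Omega}(X\cdot n)|v|^2=2\operatorname{Re}\sum_{j,k}\int_\Omega\partial_jX_k\,h\partial_ju\,\overline{h\partial_ku}+O(h). \]
The radial field bounds $v$. Suppose that the norm in the statement tends to zero. Taking $X=\chi(x)\partial_x$, with $\chi=-1$ for $x\le L/3$ and $\chi=1$ for $x\ge2L/3$, gives $\int|n_x||v|^2\to0$. Then $X=x\partial_x$ gives $h\partial_xu\to0$ in $L^2(\Omega)$. Finally $X=\chi(x)y\partial_y$, with $\chi\ge0$ supported off $[0,L]$, gives $\int\chi|h\partial_yu|^2\to0$. Hence $\mu(\mathcal B)=1$.
\end{proof}

\emph{From now on we assume that $\mu(\mathcal B)<1$ and that $\mu$ does not have full support}, and look for a contradiction.

\medskip
We next describe the billiard. A \emph{crossing} is a unit vector based on a diameter and transversal to it. It is an \emph{entry} if it points into the wing and an \emph{exit} otherwise. Let $y$ be its height and $\alpha\in(-\pi/2,\pi/2)$ its angle of elevation, and put
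\[ p=y\cos\alpha,\qquad \theta=\arccos|p|,\qquad D=\cos\alpha-|p| . \]
Thus $\theta$ is the angle at which the ray meets the circle, and $D\le C\theta^2\cos\alpha$. The \emph{singular lines} $D=0$ consist of the rays through junctions; on them we identify $\alpha$ with $-\alpha$. Let $\Sigma$ be the set of crossings with $\theta>0$. The flux of $\mu$ is a finite invariant measure on $\Sigma$. Its support $K$, which may be empty, is not all of $\Sigma$.

An orbit alternates between \emph{passages} through a wing and \emph{flights} across the rectangle. With $n$ the number of reflections, their derivatives in the variables $(\alpha,p)$ are, up to sign,
\begin{equation}\label{e:shear}
\begin{pmatrix}1&a\\0&1\end{pmatrix},\ \ a=\frac{2n}{\sin\theta}\asymp\frac1{\theta^2};\qquad
\begin{pmatrix}1&0\\b&1\end{pmatrix},\ \ b=L\cos\alpha+2n|\sin\alpha|\asymp\frac1{\cos\alpha}.
\end{equation}
Indeed, a reflection in the circle turns the ray by $2\theta$ and keeps its angular momentum, while an unfolded flight only changes the centre about which that momentum is taken. Vectors with $d\alpha\,dp\ge0$ therefore grow geometrically. This is the familiar defocusing mechanism \cite{Bu,Wo}. We call their images \emph{unstable}, and define stable vectors by reversing time. The \emph{size} $[U]$ of an unstable vector is $|dp|$ at an entry and $\theta|d\alpha|$ at an exit. We need four consequences of these formulas.

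\smallskip
(C1) Since $1-|y|\le\theta^2/2$ and $|\alpha|\le\theta$, consecutive passages and the flight between them satisfy
\[ \theta_{i+1}^2\le C\theta_i,\qquad\theta_i^2\le C\theta_{i+1},\qquad|\alpha|\le C(\theta_i^2+\theta_{i+1}^2). \]
A passage changes $\cos\alpha$ by a bounded factor.

(C2) We have $|dD(U)|\le C[U]$. Conversely $|dD(U)|\ge c[U]$ at entries with $D\le c\cos\alpha$ and at exits with $D\le c\theta^2\cos\alpha$. At an exit this holds because $|dp|\le\frac12\sin\theta\,|d\alpha|$. At an entry, either the two terms of $dD$ have the same sign or $b\ge2|\sin\alpha|$. In the same way, the tangent to a singular line becomes unstable and is never again tangent to a singular line.

(C3) The difference of two orbits with the same numbers of reflections obeys \eqref{e:shear} with averaged coefficients. The relative variation of $a$ or $b$ is $O(|\Delta\alpha|)$, with $\Delta\alpha$ taken after the step, and these errors sum geometrically. In particular, suppose that an unstable displacement has linearized size at most $\eps D$ at all crossings before a crossing $e$, with $\eps$ small. Then the two orbits make the same reflections, and the linearization is correct up to $e$ inclusive within a factor $1+O(\eps)$.

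(C4) By (C2), only countably many orbits have two singular crossings. By recurrence, the flux on $\{D=0\}$ is a sum of atoms on closed orbits. Let $\gamma$ be such an atom and $C_\gamma$ a large constant. A crossing near $\gamma$ whose distance from $\gamma$ is at least $C_\gamma D$ is called a \emph{turn}. Its displacement from $\gamma$ is nearly tangent to the singular line, so it grows in both directions of time. While the orbit stays near that of $\gamma$, it has no other turn, and $D$ at its other crossings is at least a constant times that displacement.

\begin{prop}\label{p:K}
The set $K$ contains no Lipschitz arc whose slope $dp/d\alpha$ stays in a compact subset of $(0,\infty)$.
\end{prop}
\begin{proof}
Let $\Lambda>1$ be a lower bound for the growth rate in \eqref{e:shear}. Suppose that the $k$-th crossing of a point has $D\ge C\eps\Lambda^{-k}$ for all $k\ge0$. Pulling back short arcs of negative slope and taking a limit gives a stable curve of radius $\eps$ through this point.

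The $k$-th condition fails on a set of area $O(\eps\Lambda^{-k})$. For fixed $k$, this set meets the $c\eps$-neighbourhood of our arc in area $o(\eps)$, since by (C2) only countably many points of the arc have singular orbits. Hence, for small $\eps$, a set of positive area has stable curves meeting the arc. If the arc lay in $K$, these orbits would be asymptotic to $K\ne\Sigma$, contrary to ergodicity.
\end{proof}

\medskip
We now separate variables. In the rectangle, extend $u$ by odd reflections to be $4$-periodic in $y$. Its modes with $\sqrt{1-\eta^2}\ge h^{1/4}$ have the form
\[ (1-\eta^2)^{-1/4}a^\pm_\eta e^{i(\eta y\pm x\sqrt{1-\eta^2})/h},\qquad\eta=\sin\alpha . \]
For each sign, and for $x=0$ or $x=L$, let $f(y)$ be their sum with the first factor omitted. Since $\sum|a^\pm_\eta|^2/\cos\alpha\le C$, these functions are bounded in $L^2$, and their mass in $\{\cos\alpha\le t\}$ is $O(t)$. A flight acts on them by a Fourier multiplier which quantizes the shear $y\mapsto y+L\tan\alpha$.

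In a wing use polar coordinates $(\rho,\vartheta)$. Let $\nu_1>\nu_2>\cdots$ be the zeros of $\nu\mapsto J_\nu(\lambda)$ with $\nu\ge\lambda/2$. Let $e_j$ be $J_{\nu_j}(\lambda\rho)$, normalized in $L^2((0,1),d\rho/\rho)$ with $e_j'(1)<0$. Then
\[ \int_0^1ue_j\,\frac{d\rho}\rho=(h\nu_j)^{-1/2}\big(c_j^+e^{i\nu_j\vartheta}+c_j^-e^{-i\nu_j\vartheta}\big). \]
The $e_j$ are orthonormal and exponentially small for $\rho<1/3$, so $\sum|c_j^\pm|^2\le C$. For each sense of rotation, with $\vartheta\in\{0,\pi\}$ measured in that sense, put
\[ f(\phi)=(2\pi)^{-1/2}\sum_jc_je^{i\nu_j\vartheta+i(j-1/4)\phi}. \]
The corresponding classical variables are the action and angle of the radial motion,
\[ h(j-\tfrac14)=(\sin\theta-\theta\cos\theta)/\pi,\qquad\phi=\pi(1\pm\alpha/\theta). \]
The singular line is $\phi\in2\pi\ZZ$, and a passage is the shear $\phi\mapsto\phi+\pi^2/\theta$.

Both shears can be arbitrarily strong, so we break them into bounded steps. Fix a small $\theta_0$ and constants $1\gg\eps_1\gg\eps_2\gg\dots\gg\eps_5>0$, and put $\theta_*=h^{1/4-\eps_2}$. A \emph{chart} consists of one of the functions $f$ and a scale $\kappa\in2^{\ZZ}$. In it position is measured in units of $\sqrt{h\kappa}$ and momentum in units of $\sqrt{h/\kappa}$, so that Planck's constant is $1$. Distances in charts refer to these units. We use the following scales, rounded to powers of two:
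\[
\begin{array}{l|cc}
&\text{at either end}&\text{for the shear}\\\hline
\text{flight}&\max(\theta,\theta_*)/\cos^2\alpha&2/\cos^3\alpha\\
\text{passage with }\theta_*\le\theta<\theta_0&\theta^{-3}&\theta^{-4}
\end{array}
\]
Each flight, and each such passage, is performed as follows. We double $\kappa$, one step at a time, from its initial value to the value for the shear. We apply the shear. Then we halve $\kappa$ until it has its final value. The change of variables between a flight and such a passage is one more step. A passage with $\theta\ge\theta_0$ is a single step between flight charts. Passages with $\theta<\theta_*$ and flights with $\cos\alpha<h^{\eps_3}$ are not performed at all.

This defines an injective, area preserving, partially defined map $S$ on a union $\mathcal C$ of regions in $O(T)$ charts. By \eqref{e:shear} and the choice of scales, $dS$ and its inverse are bounded, and $S$ is uniformly hyperbolic. Each branch extends to balls of radius $h^{-2\eps_3}$, on which it is affine up to $O(h^+)$.

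For $z\in\mathcal C$, let $f_z$ be the function of the chart, viewed on $\RR$ and translated in phase space so that $z$ is the origin. With $g$ the normalized Gaussian, define the Husimi measure and its mass by
\[ dm=(2\pi)^{-1}|\langle f_z,g\rangle|^2dz,\qquad W=m(\mathcal C). \]
Then $c\le W\le CT$, the lower bound coming from Proposition \ref{p:flux}.

Rescalings and shears are smooth across the singular lines, after unfolding in $y$. For the other steps we count those lines as discontinuities. There are also artificial discontinuities, at the thresholds and roundings above. These are level sets of functions whose logarithms vary by $O(h^+)$ on balls of radius $h^{-2\eps_3}$. Multiply all thresholds by a common factor in $[1,2]$ and average over it. For a suitable factor, the $h^{-2\eps_3}$-neighbourhoods of the artificial discontinuities and of their images have Husimi mass $O(h^+)$. We fix such a factor.

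Let $\delta(z)$ be the smaller of $h^{-\eps_3}$ and the distance from $z$ to the discontinuities of $S$, and put $\delta=0$ where $S$ is undefined. Let $\|\cdot\|_*$ be the norm dual to $\|(1+t^2-\partial_t^2)^{N_0}\psi\|_{L^2}$, for a large fixed $N_0$.

\begin{prop}\label{p:step}
There are metaplectic operators $\mathcal M_z$, quantizing $dS(z)$ up to a phase, such that
\[ \int_{\mathcal C}\big(\|f_z\|_*^2+\delta(z)^2\|f_{Sz}-\mathcal M_zf_z\|_*^2\big)dz\le CW. \]
\end{prop}
\begin{proof}
The first term is dominated by an average of the Husimi density around $z$ against a weight of high polynomial decay. Its integral is $O(W)$ by the choice of thresholds. The same holds with $N_0-1$ in place of $N_0$.

Rescalings are exact. We claim that every other step is given by a Fourier integral operator with unitary principal symbol, when tested on functions supported on the correct side of the singular line. For shears this operator is the multiplier itself, the Bohr--Sommerfeld rule giving $h\nu_j$ as a symbol in $h(j-\frac14)$.

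Consider the change of variables at angle $\theta$. In the variable $(1-\rho)/\theta^2$ the radial equation is a Schr\"odinger equation with a uniformly smooth, nearly linear potential and with small parameter $h/\theta^3\le h^{1/5}$. Pairing the flight function with a test function supported in $|y|<1$ amounts to taking the Wronskian of $u$, over the diameter, with Cauchy data having that support up to $O(h^\infty)$. Expand these data in the $e_j$. The remaining radial modes are negligible by ellipticity. By WKB, the $e_j$ are restrictions of a smooth family of Lagrangian distributions defined also for $\rho>1$. Poisson summation then shows that the expansion is a Fourier integral operator for the action--angle map. It is isometric, and the two flux normalizations agree because $|p|=\rho\cos\alpha$. The opposite sense of rotation enters only at lower order.

For a passage with $\theta\ge\theta_0$, take the microlocalized, flux normalized trace of $u$ on a transversal through the middle of one of its chords. This is bounded in $L^2$. The reflected geometrical optics solution with the above Cauchy data, inserted in Green's formula, relates this trace to the function at the entry. It is related to the function at the exit in the same way. Each of these two relations involves only one singular line, and we compose the resulting estimates.

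Now expand the phase to second order and the amplitude to order zero on a ball of radius $h^{-2\eps_3}$. This gives $\mathcal M_z$ with a relative error $O(h^{c-C\eps_3})$, where $c>0$ does not depend on $\eps_3$. The part of a test function outside the ball is negligible when $N_0$ is large. Since all the functions involved are bounded in $L^2$, these errors contribute $O(h^+)$ to the integral. Near a singular line, first cut the test function off to $|t|\le c\delta(z)$. The remainder is $O(1/\delta(z))$ in the norm of index $N_0-1$, so it contributes $O(W)$.
\end{proof}

This estimate for a single step lets us replace the state by classical orbits. We call a finite orbit $(z_k)$ of $S$ a \emph{segment}.

\begin{prop}\label{p:orbits}
There is a finite measure on segments, with points $w_k$ attached to the $z_k$, such that $\sum_k\delta_{w_k}$ integrates to $m$, $|z_k-w_k|\le h^{-\eps_3}$, and $\sum_k|z_k-w_k|$ integrates to $O(W)$. All steps inside a segment have $\delta\ge1$. Apart from \emph{accidental} ends, of total mass $O(h^+)$, each of the two ends of a segment is one of the following:
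\begin{itemize}
\item a \emph{cut} end, adjacent to a passage with $\theta<\theta_*$;
\item a \emph{singular} end, adjacent to a step with a singular line. The distances of these ends from the singular lines integrate to $O(W)$.
\end{itemize}
\end{prop}
\begin{proof}
Let $F$ be $1$-Lipschitz with $|F|\le\delta$. By Proposition \ref{p:step},
\[ 2\pi\int F\,d(S^*m-m)=\int F(z)\big(|\langle f_z,\mathcal M_z^{-1}g\rangle|^2-|\langle f_z,g\rangle|^2\big)dz+O(W). \]
For a frozen $\mathcal M_z$, the bracket is the convolution of the Wigner distribution of $f$ with a Schwartz function of integral zero. It is therefore the divergence of a vector field of size $O(\|f_z\|_*^2)$, depending smoothly on the matrix $dS$. Since $\delta|d^2S|\le C$, integration by parts shows that the right side is $O(W)$.

Apply Kantorovich duality on each domain of smoothness, with one point added at distance $\delta(z)$ from each $z$. We get a partial coupling of $m$ and $S^*m$ of cost $O(W)$, where a matched pair pays its distance and an unmatched point pays $\delta$. Define a Markov chain which jumps from $w$ to a partner $w'$ and then moves to $Sw'$. Stop it at unmatched points, at jumps longer than $h^{-\eps_3/2}$, and also with probability $h^{\eps_3}$ at every step. Started from the part of $m$ which has no predecessor, the chain has total occupation measure $m$.

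The bounds in \eqref{e:shear} involve only $\theta$, $\alpha$ and the numbers of reflections. They persist along these pseudo-orbits when each branch is continued past its boundary. If $j_l$ denotes the jumps, the usual contraction argument for shadowing gives an exact orbit of the continued branches with
\[ |z_k-w_k|\le\Delta_k:=C\sum_le^{-c|k-l|}j_l . \]
Break it at each step where $\delta(w_k')\le\Delta_k+j_k+1$. The pieces are orbits of $S$, and the new ends obey the required bound. Ends due to long jumps, random stopping, artificial discontinuities, unmatched points with $\delta\ge h^{-\eps_3/2}$, or omitted flights have mass $O(h^+)$.
\end{proof}

Let $\bar m$ be the integral of $\sum_k\delta_{z_k}$. Points within $CT$ steps of an accidental end have mass $O(h^+)$, and we ignore them. Numbers of steps, crossings or ends will always be integrated over segments.

\begin{prop}\label{p:rare}
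The number of crossings with $\theta\cos\alpha\le t$ is $O(W/\log(1/t))$ for fixed small $t$. For fixed $r$, the points within distance $r$ of a discontinuity of $S$ or $S^{-1}$ have $\bar m$-measure $o(W)$. The number of ends is $o(W)$.
\end{prop}
\begin{proof}
A crossing with $\theta\cos\alpha\le t$ is adjacent, in its segment, to at least $c\log(1/t)$ rescalings. This gives the first claim and disposes of cut ends. For singular ends the third claim follows from the second and Markov's inequality.

To prove the second claim we may stay in a compact subset of $\Sigma$. There the Husimi measures converge to the flux of $\mu$, as one sees by moving $f$ with its multiplier to an interior section. By (C4) it suffices to work near one atom $\gamma$. A point within $r$ of the singular line and at distance at least $r'\gg r$ from $\gamma$ is a turn. For any fixed $n$, if the neighbourhood of $\gamma$ is small, the $n$ steps next to it on its own side of the crossing contain no turn and have $\delta\ge cr'$. Such points therefore have mass at most $CW/n+CnW/r'+o(W)$.

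It remains to show that a ball of fixed radius about $\gamma$ has Husimi mass $o(1)$. Let $x_k$ be the arclength coordinates of the reflections of the closed orbit, and $\theta_k$ the angles with the boundary. The functions
\[ t\mapsto h^{1/4}(\sin\theta_k)^{-1/2}e^{-it\cos\theta_k/\sqrt h}\,v(x_k+\sqrt h\,t) \]
have weak limits $V_k\in L^2(\RR)$. Let $P_k(t)$ be $\frac12t^2\sin\theta_k$ on a curved side of $x_k$ and $0$ on a flat side, and put $V_k^\pm=e^{\mp iP_k}V_k$. We have $\int_{\partial\Omega}v\bar w=0$ for any free beam $w$ along a chord. In the limit this says that $V^-_{k+1}$ is the image of $V_k^+$ under the metaplectic operator of that chord. Green's formula also identifies the weak limit of $f_\gamma$ with a metaplectic image of one of these functions. So we must prove $V_0=0$, where $x_0$ is a junction.

Test $V_0^+$ against $e^{i\omega t}g(t)$, with $|\omega|$ large, and carry this Gaussian round the orbit. Its centre starts on the tangent to the singular line. By (C2), at each later visit to a junction its distance from $t=0$ is at least $c|\omega|$ times its width, and that distance grows geometrically. At each visit we can thus replace $P_k$ by a quadratic polynomial, with error $Ce^{-c\omega^2}$. Up to errors of this size, the Gaussians obtained in $n$ periods live on intervals with bounded overlap. Hence
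\[ |\langle V_0^+,e^{i\omega t}g\rangle|\le Cn^{-1/2}+Cne^{-c\omega^2}. \]
Taking $n\approx e^{c\omega^2/2}$ shows that the Fourier transform of $gV_0^+$ has Gaussian decay. So $V_0^+$ is analytic, and by reversing time so is $V_0^-$. They agree on a half-line, hence everywhere. Thus $(e^{2iP_0}-1)V_0=0$ on the other half-line, and $V_0=0$.
\end{proof}

Next we show that in the expanding and contracting directions $\bar m$ describes the state far below the Planck scale. For $M\gg1$, take in each chart a smooth partition $\sum\chi_Q^2=1$ on a grid of mesh about $M^2$, unfolding the flight charts in $y$. The supports $Q$ are called \emph{windows}. Let $n_+>0$ and $n_-<0$ be the first times at which $\|dS^n\|\ge M$ at the centre of $Q$; they are $O(\log M)$. The window is \emph{clear} if $\delta\ge M^{C_0}$ on the orbit of its centre between those times, where $C_0$ is a large constant. A unit linear form $\ell$ is \emph{admissible} if $|\ell\circ(dS^n)^{-1}|\le C/M$ for $n=n_+$ or for $n=n_-$. We write $\ell^w$ for its Weyl quantization.

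\begin{prop}\label{p:window}
Let $M\le h^{-\eps_4}$. To each clear window one can attach $f_Q\in L^2(\RR)$ and $E_Q\ge0$, with $\sum E_Q\le CWM^{-1/2}$, such that for all admissible $\ell$ and all bounded Lipschitz $\psi$,
\[ \Big|\langle\psi(\ell^w)f_Q,f_Q\rangle-\int\chi_Q^2\,\psi(\ell)\,d\bar m\Big|\le E_Q(\sup|\psi|+\Lip\psi). \]
\end{prop}
\begin{proof}
Put $f_Q=\chi_Q^wf$ and normalize $\sup|\psi|+\Lip\psi=1$. Choose a point within distance $1$ of the centre along whose orbit the errors of Proposition \ref{p:step} are at most average. Let $A$ be the affine approximation of $S^n$ there, and $\hat A$ its quantization. Let $f'$ be the function of the final chart, and $\chi'=\chi_Q\circ A^{-1}$. Iterating Proposition \ref{p:step} and using the exact covariance of Weyl quantization gives $\hat Af_Q=(\chi')^wf'$, up to errors whose squared norms sum to $O(M^{C-2C_0}W)$. Here $C$ does not depend on $C_0$.

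The functions $\chi'$ and $\psi\circ\ell\circ A^{-1}$ vary on the scale $M$. We now make four replacements.

First replace the spectral measure of $(\ell\circ A^{-1})^w$ by the corresponding marginal of the Husimi measure of $(\chi')^wf'$. This convolves it with a Gaussian of width $O(1/M)$.

Next replace that Husimi measure by $\chi'^2m$. On the coherent state centred at $z$, the operator $(\chi')^w$ acts as $\chi'(z)+O(1/M)$, with rapid decay off the support of $\chi'$.

Then replace $m$ by $\bar m$, using the bound on $\sum|z_k-w_k|$.

Finally pull $\bar m$ back by $S^n$, which differs from $A$ by $O(h^+)$. This is exact except for segments which end on the way. Those ends have $\delta\ge M$, so their mass is $O(W/M)$.

Each point lies in the images of $O(\log M)$ windows. Hence the errors sum to $O(WM^{-1}\log^2M)$.
\end{proof}

Here is the uncertainty principle that we need. Unlike the one in \cite{BD}, it allows the gaps to be missing at some scales, which may depend on the point. Say that a closed set $X\subset\RR$ has an \emph{$(A,r)$-gap at $x$} if it misses an open interval of length $r/A$ contained in $[x-Ar,x+Ar]$.

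\begin{prop}\label{p:gaps}
Let $f_h$ be random unit vectors in $L^2(\RR)$ and $X_h,Y_h$ random closed sets. Suppose that the mass of $f_h$ off $X_h$ and the mass of $\hat f_h$ off $Y_h$ tend to zero in expectation. Draw $x$ from $|f_h|^2$ and $\xi$ from $|\hat f_h|^2$. Then there is no $A$ with the following property: for every $r\ge1$ and all small $h$, each of the events ``$X_h$ has an $(A,r)$-gap at $x$'' and ``$Y_h$ has an $(A,r)$-gap at $\xi$'' has probability at least $9/10$.
\end{prop}
\begin{proof}
Suppose that there is such an $A$. Draw $z=(x,\xi)$ instead from the Husimi measure of $f_h$. This changes each marginal by Gaussian noise. So for large $r$, each set has a $(2A,r)$-gap with probability at least $4/5$.

For any $\varphi\in L^2$ we have $\int\|\varphi_z\|_*^2dz=C\|\varphi\|^2$. Hence $(f_h)_z/\langle(f_h)_z,g\rangle$ is bounded in mean square for $\|\cdot\|_*$, and so it is tight in a slightly weaker norm. Take a joint limit in law $(F,X,Y)$ of this distribution and the sets $X_h-x$, $Y_h-\xi$. Then $\langle F,g\rangle=1$. The same identity, applied to the parts of $f_h$ with position off $X_h$ or frequency off $Y_h$, shows that $F$ is supported in $X$ and $\hat F$ in $Y$.

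Having a gap is a closed condition. So with positive probability $X\ne\RR$ and $Y$ has $(2A,r)$-gaps at $0$ for an unbounded set of $r$. Convolve $F$ with a narrow bump, and multiply it by a Schwartz function with narrow spectrum. We get a nonzero Schwartz function which vanishes on an interval, and whose Fourier transform has infinitely many gaps comparable to their distance from $0$. This contradicts Beurling's theorem.
\end{proof}

\medskip
To find gaps we introduce a clock. Carry an unstable vector $U$ along each segment, starting it a few crossings earlier on the billiard orbit. Let $s_k$ be the logarithm of its length in the $k$-th chart. These \emph{times} span an interval $I$. A \emph{sample} is a point $z_k$ of a segment, drawn from $\bar m/W$, together with a time $s$ uniform in $[s_k,s_k+C]$. By uniform hyperbolicity, the law of $s$ is comparable to $W^{-1}$ times Lebesgue measure, integrated over segments. When comparing samples in one window we set their clocks to agree.

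List the crossings which a segment traverses, followed by the one at which it stops. If it stops at a passage with $\theta\ge\theta_0$, include both of its crossings. For a crossing $e$ put
\[ \sigma_e=\min\Big(\log\frac{[U]}D,\ \max I\Big),\qquad
\tau_e=\begin{cases}\log([U]/\cos\alpha)&\text{at an entry},\\ \log([U]/(\theta^2\cos\alpha))&\text{at an exit}.\end{cases} \]
A unit cell at time $s$ arrives at $e$ with size $e^{-s}[U]$. It is small compared with the spacing of the singular lines when $s\gg\tau_e$, and it misses them when $s\gg\sigma_e$. If the segment traverses $e$ at step $k$, then $s_k-\sigma_e$ is, up to $O(1)$, the logarithm of the distance to the singular line in the chart.

Let $e(s)$ be the first crossing with $\sigma_e>s$. The intervals of $I$ on which $e(s)$ is constant are called \emph{runs}. Let $q_-(s)$ and $q_+(s)$ be the distances from $s$ to the two ends of its run, and put $q_0(s)=s-\tau_{e(s)}$. On the \emph{last run}, where $e(s)$ does not exist, put $q_0=-\infty$. At a singular end the last run has length $O(\log(2+\delta))$. So by Propositions \ref{p:orbits} and \ref{p:rare}, these last runs have total length $o(W)$.

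Let $N\to\infty$ slowly enough that all the preceding $o(W)$ bounds may be used with constants depending on $N$. We may assume that $(q_-,q_+,q_0)$ converges in law, infinite values being allowed. Then, for slow $N$, with probability $1-o(1)$ none of $q_-,q_+,|q_0|$ lies in $[N^{1/4},N^2]$. Call $s$ \emph{forward free} if $q_0(s)<-N^2$. Reversing time gives the notion of \emph{backward free}, and times $\sigma_e^-$ before which a cell, run backward, misses the singular line at $e$.

\begin{prop}\label{p:free}
With probability $1-o(1)$, a sample is forward free or backward free.
\end{prop}
\begin{proof}
Call a sample \emph{bad} if one of the following holds, in either direction of time.
\begin{enumerate}
\item[(a)] Within $N$ steps the segment ends or has $\delta\le e^{N^2}$; or $s$ is within $N$ of the last run at a singular end.
\item[(b)] The time $s$ is within $N^{1/3}$ of an endpoint of a run longer than $N^{2/3}$.
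\item[(c)] Some crossing with $|\sigma_e-s|\le N$ is at distance at least $1/N$ from $K$.
\item[(d)] At least $N$ crossings have $|\sigma_e-s|\le N^{1/2}$.
\item[(e)] One of $q_-,q_+,|q_0|$ lies in $[N^{1/4},N^2]$.
\end{enumerate}
Each event has probability $o(1)$. For (b) and (d) this is just counting. For (a) and (c) we use Proposition \ref{p:rare} and the definition of $K$. All other samples are \emph{good}.

Use windows with $M=N$. A window containing a good sample is clear. Let $x$ be the unit linear form whose kernel is most contracted by the next $N$ steps, and define $\xi$ likewise from the past. They are admissible and uniformly transversal. After $N$ steps, two good samples $z,z'$ of the window differ, up to $o(1)$, by an unstable vector comparable to $(x'-x)e^{-s}U$. From then on (C3) applies.

Suppose that $z'$ follows $z$ in this way towards $e(s)$. Its segment cannot stop earlier at a singular end, by (a). If it stops earlier at a cut end, then $z$ meets the same passage with $\theta\asymp\theta_*$. In that case $z$ either stops too, or has $\tau\ge s+T/9$ at the exit. So $z$ is free. Moreover, a good free sample has $q_-\ge N^2$, so the whole window follows it. Consequently, if one good sample in a window is forward free, all of them are.

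Let $X_Q$ be the closure of the set of values of $x$ on the good samples of $Q$. We claim:

\smallskip\noindent
($*$) \emph{For every $\eps>0$ there is an $A$ such that, for each fixed $r\ge1$ and outside an event of probability $\eps+o(1)$, the set $X_Q$ has an $(A,r)$-gap at every sample which is not forward free.}

\smallskip
Evaluate $e$, $q_\pm$ and $q_0$ at the time $s'=s-\log r$, whose density is bounded independently of $r$. Outside probability $\eps+o(1)$, and for some $B=B(\eps)$, we have $q_0\ge-B$, and either both $q_\pm\ge N^2$ or both $q_\pm\le B$. In the latter case each crossing accounts for a bounded amount of time, so the position of $e$ is governed by the flux. By Proposition \ref{p:rare} we may then assume that $e$ lies in a fixed compact subset of $\Sigma$. We may also assume that either $q_0\le B$, or $e$ is within $e^{-N^2}$ of one of finitely many atoms $\gamma$ and is not a turn. Here we used that turns this close to $\gamma$ number $o(W)$, by (C4).

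Consider good samples $z'$ with $|x'-x|\le re^{-B'}$, where $B'\gg B$. All crossings before $e$ have $\sigma\le s'$, so $z'$ follows $z$ up to $e$ with small distortion. There are three cases.

If $q_\pm\ge N^2$, then $D$ at $e$ is negligible for $z$ on the present scale. By (C2), a sample with $|x'-x|\asymp re^{-B'}$ has $\sigma_e=s'+O(B')$. Its earlier crossings have $\sigma\le s-cN$. So it is bad by (b), and we have a gap.

If $q_\pm\le B$ and $q_0\le B$, our range of $x'$ maps at $e$ onto an unstable arc whose length is bounded below. By Proposition \ref{p:K} and compactness, a subarc of definite length stays a definite distance from $K$. Samples arriving there are bad by (c).

In the remaining case, magnify by $1/D$ about $\gamma$. Our range of $x'$ becomes, in the limit, a short unstable line segment at a bounded distance from the origin. The return map becomes positively homogeneous, piecewise linear and area preserving. A vector which never becomes unstable under this map shrinks geometrically, so such vectors fill no sector. By compactness, a subsegment of definite length becomes unstable after a bounded number of steps. For samples in it, the displacement from the closed orbit and the vector $U$ then grow at the same rate for $N$ periods. By (C2), all the crossings near $\gamma$ during those periods have $\sigma=s'+O(1)$. These samples are bad by (d), or by (a) if the segment stops. This proves ($*$).

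The same claim holds backward, for $\xi$. Suppose that samples which are free in neither direction have probability bounded below. Among the windows containing a good one, choose $Q$ at random with weight $\int\chi_Q^2\,d\bar m$. By Proposition \ref{p:window}, the spectral measures of $x^w$ and $\xi^w$ in $f_Q/\|f_Q\|$ are asymptotically the laws of $x$ and $\xi$ in $Q$. After a bounded rescaling and a metaplectic conjugation, these operators are position and momentum. Thicken the two sets by $o(1)$ and take $\eps$ small in ($*$). This contradicts Proposition \ref{p:gaps}.
\end{proof}

We now locate the free times. Give the $i$-th passage the \emph{depth} $d_i=\log(1/\theta_i)$, and call it \emph{deep} if $d_i\ge N$. There are $o(W)$ deep passages, so we may suppress errors of $O(1)$ for each of them. Let $t_i$ be the time of the shear in the preceding flight. By \eqref{e:shear} and the table of scales, a deep passage has $|dp(U)|\asymp e^{t_i-T/2}$. It occupies the \emph{block} $[t_i,t_{i+1}]$, of length $2d_i$, with its entry at $t_i+d_i/2$ and its exit at $t_i+3d_i/2$. Put
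\[ F_i^+=t_i-T/2+[2d_i,3d_i],\qquad F_i^-=t_{i+1}+T/2-[2d_i,3d_i]. \]

At an entry, $\tau_e$ exceeds the preceding $\sigma$ by at most $\log(1/\cos\alpha)+C$. Flights with $\cos\alpha\le t$ number $O(t)$, so the free times for which $e(s)$ is an entry have measure $o(1)$. At an exit, $\tau_e$ exceeds the preceding $\sigma$ by at most $d_i+C$, and for a deep passage $\tau_e$ is the right endpoint of $F_i^+$. Hence almost every forward free time lies in $F_i^+$ for a deep passage $i$ which either has $e(s)$ as its exit or lies at a cut end. The same holds backward with $F_i^-$.

The essential point is that $|F_i^+|+|F_i^-|$ is exactly the length of the block.

Call a passage \emph{complete} if the segment traverses both of its crossings. If the passages $i$ and $i+1$ are deep and complete, let $G_i^+$ be the interval between $F_i^+$ and $F_{i+1}^+$, and $G_{i+1}^-$ the interval between $F_i^-$ and $F_{i+1}^-$. Then
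\begin{equation}\label{e:G}
|G_i^+|=2d_{i+1}-d_i,\qquad|G_{i+1}^-|=2d_i-d_{i+1}.
\end{equation}
By (C1), consecutive depths differ by at most a factor $2$. So the $F_i^+$ are disjoint and in order, as are the $F_i^-$, and each $G$ is at most three times as long as either neighbouring $F$. Let $F^\pm$ and $G^\pm$ be the unions over deep complete passages.

\begin{prop}\label{p:count}
Outside a set $\mathcal E$ of times of measure $o(W)$, we have $F^+=G^-$ and $F^-=G^+$, and these two sets partition $I$. Outside $\mathcal E$ the forward free times are those of $F^+$, and for $s\in F_i^+$ the crossing $e(s)$ is the exit of passage $i$. The same holds backward.
\end{prop}
\begin{proof}
Define the \emph{surplus} of a deep passage as the length of its block within $I$, minus the lengths within $I$ of those of $F_i^\pm$ which can contain free times. By Proposition \ref{p:free},
\begin{equation}\label{e:count}
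\text{total surplus}+\text{time outside deep blocks}+\text{overlap of these intervals}\le o(W).
\end{equation}
The surplus of a complete passage is $|F_i^+\setminus I|+|F_i^-\setminus I|$.

Consider a passage of depth $d$ at a singular end. If the segment stops at its entry, the surplus is $d/2$. If it stops at its exit, we have $3d/2$ of the block and at most $(5d-T)_+/2$ of $F_i^-$. The surplus is then at least
\[ \min(d/2,\ T/2-2d)\ge2\eps_2d . \]
Segments which start at the passage are symmetric, and if a segment both starts and stops there the bound doubles.

At a cut end, put $d_*=(\frac14-\eps_2)T$. We have $d_*/2$ of the block, and the surplus is $\min(d_*/2,\,2d-T/2)\ge-2\eps_2T$. This may be negative, and we must compensate for it. Call the end \emph{favourable} if $d\ge(\frac14+\eps_1)T$ or if its flight has $|\alpha|\ge h^{3/8-\eps_1}$. In the first case its own surplus is at least $\eps_1T$. In the second case (C1) shows that the passage at the other end of the flight has depth
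\[ T/10\le d'\le(\tfrac3{16}-\tfrac{\eps_1}2)T . \]
If that passage is incomplete, its surplus is at least $T/20$. If it is complete, then at least $\eps_1T$ of one of its intervals $F^\pm$ lies beyond the cut end. A passage is used in this way at most twice.

We claim that the unfavourable ends number at most twice the favourable ones, up to $O(h^+)$. Let $f_0$ and $f_\pi=\mathcal Uf_0$ be the wing functions, restricted to the modes with $h^{1/4+2\eps_1}\le\theta<\theta_*$. Here $\mathcal U$ is the multiplier $e^{i\pi\nu_j}$. The change of variables in Proposition \ref{p:step} is still valid in this range. Let $\chi(\phi)$ be a smooth cutoff to distance $w=h^{1/8-C\eps_1}$ from $\pi\ZZ$. Up to $O(h^+)$, the unfavourable ends at the entry number at most $\|\chi f_0\|^2$, and the favourable ones at the exit number at least $\|(1-\chi)f_\pi\|^2$. By this and its time reverse, it suffices to show that $\|\chi\mathcal U\chi\|=O(h^+)$.

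Split the modes into groups of $H=1/w$ consecutive indices. The resulting pieces of $\chi\mathcal U\chi$ are almost orthogonal. On each group $|\partial_j^3\nu_j|$ is comparable to a number $\zeta=h^{1/4+O(\eps_1)}$. Van der Corput's third derivative test \cite[Theorem 5.11]{Ti} bounds the kernel of the corresponding multiplier by $C(H\zeta^{1/6}+H^{1/2}\zeta^{-1/6})$. Multiplying by $w$ gives $\|\chi\mathcal U\chi\|\le h^{1/48-C\eps_1}$, which proves the claim.

Since $\eps_2\ll\eps_1$, it now follows from \eqref{e:count} that the cut ends number $o(W/T)$. Then every term in \eqref{e:count} is $o(W)$, and so is the total depth of the passages at singular ends. Thus $F^+$ and $F^-$ partition $I$ up to $o(W)$, and the statement about free times follows from Proposition \ref{p:free}.

Finally, sum \eqref{e:G} over a maximal string of deep complete passages. The result is $\sum d_i$, up to a multiple of the depths at the two ends of the string. By (C1), those are controlled by the time spent in the adjoining passages, which totals $o(W)$. A $G$ which sticks out of $I$ has a neighbouring $F$ outside $I$, so such intervals are negligible too. Hence $G^\pm$ fills $I\setminus F^\pm$ up to $o(W)$.
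\end{proof}

We are ready for the precise form of the theorem.

\medskip\noindent
{\bf Theorem$'$.} {\em Let $\Omega$ be any Bunimovich stadium and $\mu$ a semiclassical measure of its Dirichlet eigenfunctions. Then
\[ \mu(\mathcal B)=1\qquad\text{or}\qquad\operatorname{supp}\mu=\overline\Omega\times S^1 . \]
Consequently, for every nonempty open $\omega\subset\Omega$ and every $\eps>0$ there is $c>0$ such that
\[ \int_\omega|u|^2\ge c \]
for all normalized eigenfunctions with $\|\partial_xu\|\ge\eps\lambda$, and for all those having mass at least $\eps$ at distance at least $\eps$ from $R$. If $\omega$ meets both diameters, such a bound holds for all normalized eigenfunctions.}

\begin{proof}
For the dichotomy we must show that the situation of Proposition \ref{p:count} is impossible. Let $\iota\to0$ slowly. Call a time \emph{regular} if it is not in $\mathcal E$ and $\mathcal E$ has density at most $\iota$ in every interval containing it. By the maximal inequality, irregular times have measure $o(W)$.

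\smallskip
\emph{Matching passages.} Suppose that $F_i^+=[\beta-d,\beta]$, where $d=d_i$, contains a regular time. Then $G^-$ covers all but $\iota d$ of it. Each $G_j^-$ is flanked by intervals of $F^-$ at least a third as long. So those with an endpoint in $[\beta-d+2\iota d,\beta-2\iota d]$ have total length $O(\iota d)$, and a single $G_j^-$ must contain this whole interval. Thus $d_j\ge d/4$. Let $\beta'$ be the left endpoint of $F_j^-$.

Call $i$ \emph{matched} if $|\beta'-\beta|\le\sqrt\iota\,d$. If $|G_i^+|\ge d/2$, regularity gives the stronger bound $|\beta'-\beta|\le3\iota d$, and we call $i$ \emph{well matched}. We know that $\sum|G_i^+|=\sum d_i-o(W)$ and $|G_i^+|\le3d_i$. Hence the well matched passages have total depth at least $cW$.

Let $i$ be matched. Since all depths involved are at most $(\frac14-\eps_2)T$, we have $j<i$. For the same reason, the entry of $j$ occurs before $\beta'-T/8$ and the exit of $i$ after $\beta+T/8$. By regularity there are times outside $\mathcal E$ near $\beta-d$ and near $\beta'+d/5$. Proposition \ref{p:count} then shows that all crossings strictly between those two satisfy
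\begin{equation}\label{e:between}
\sigma_e\le\beta-0.9\,d,\qquad\sigma_e^-\ge\beta+d/6 .
\end{equation}
In particular their distance from the singular lines in the charts is at least $e^{d/2}$.

Let $\Phi^+$ be the angle $\phi$ at the exit of $i$, and $\Phi^-$ the angle at the entry of $j$. We regard them as smooth real functions near our orbit. In the chart at time $s$ their gradients are uniformly transversal, with lengths comparable to $e^{\beta-s}$ and $e^{s-\beta'}$. Their Poisson bracket $\varpi$ does not depend on the chart, and $|\varpi|=e^{o(d)}$. The formula for the shear in a passage gives
\begin{equation}\label{e:bracket}
\varpi=\pm\pi^4h\,\theta_i^{-3}\theta_j^{-3}\{p_i,p_j\}\big(1+O(\theta_i+\theta_j)\big).
\end{equation}
The last bracket is taken in the variables $(\alpha,p)$. It is an entry of the product of the positive matrices \eqref{e:shear} between the two passages.

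\smallskip
\emph{Matched passages resonate.} We show that, apart from matched passages of total depth $o(W)$,
\begin{equation}\label{e:res}
\dist(\varpi,2\pi\ZZ)\le e^{-\eps_4d/11}.
\end{equation}
Take a sample with $|s-\beta|\le\eps_5d$, and its windows with $\log M$ the power of two in $[\eps_4d,2\eps_4d)$. By \eqref{e:between} they are clear, except for a mass $O(h^+)$ of samples. By (C3), the whole window follows the sample to the passages $i$ and $j$, with the same $d_i,d_j,\beta,\beta'$ up to $O(1)$. On the window, $\Phi^\pm$ are affine and $\varpi$ is constant, up to $M^Ce^{-cd}\le M^{-1}$. The linear parts of $\Phi^\pm$ are multiples of admissible forms.

A given time is within $2\eps_5d_i$ of the right endpoint of $F_i^+$ for at most one $i$. So these windows have bounded overlap, even as $M$ varies. Also $\sum M^{-1/4}\to0$, the sum being over the values of $M$ in use. After discarding mass $o(W)$, we may therefore assume that $E_Q\le M^{-1/4}\int\chi_Q^2\,d\bar m$, and that all but a fraction $o(1)$ of the samples in $Q$ are regular.

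Consider any regular sample in $Q$. Its time lies in $F^+\cup G^+$ and in $F^-\cup G^-$, so both passages are complete for it. Regularity forces $[\beta',\beta'+d/4]$ to lie almost wholly in $G^+$, and $[\beta-d,\beta]$ almost wholly in $G^-$. Since $d_{i+1}$ and $d_{j-1}$ are at least $d/8$, this gives $|G_i^+|,|G_j^-|\ge d/10$. By \eqref{e:G} and (C1), we then have $|\alpha|/\theta\le Ce^{-d/10}$ at the exit of $i$ and at the entry of $j$. In other words,
\[ \Phi^\pm\in\pi+2\pi\ZZ+O(e^{-d/10}). \]

Let $V_\pm$ be the Weyl quantizations of $e^{i(\Phi^\pm-\pi)}$, formed with the affine approximations. Proposition \ref{p:window} gives
\[ \|V_+^kf_Q-f_Q\|+\|V_-f_Q-f_Q\|=o(\|f_Q\|),\qquad1\le k\le M^{1/10}. \]
But $V_+^kV_-=e^{\pm ik\varpi}V_-V_+^k$. So $e^{ik\varpi}=1+o(1)$ for all these $k$. Hence $\dist(\varpi,2\pi\ZZ)\le CM^{-1/10}$, which proves \eqref{e:res}.

\smallskip
\emph{Resonance creates gaps.} Return to the windows with $M=N$. Add to the bad samples the irregular ones, and those whose time lies in $F_i^+$ for a matched $i$ violating \eqref{e:res}. Bad samples still have probability $o(1)$. Consider good samples $z$ with
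\[ t:=s-(\beta-d)\in[\eps_5d,2\eps_5d] \]
for a well matched passage $i$. Their probability is bounded below. They are not backward free, because $s\in G^-\setminus\mathcal E$.

Let $z'$ be another good sample in the window of $z$. By \eqref{e:between} it follows $z$ to both passages, and its time lies in $F_i^+$. It is regular, so its interval $F_i^+$ is almost covered by a single interval of $G^-$. That interval must be $G_j^-$, since the interval of $F^-$ after it has length at least $d/4$ and cannot fit before $\beta'$. Thus $i$ is matched for $z'$, and \eqref{e:res} holds for both samples.

Suppose that $|x'-x|\ge1$. The relative change of $\theta_i$ between the two samples is comparable to $|x'-x|e^{-t}$. By (C3), the relative change of every other factor in \eqref{e:bracket} is $O(e^{-cd})$, with $c$ independent of $\eps_5$. Since $|x'-x|\le CN^2$ and $d\ge N$, we obtain
\[ e^{-3\eps_5d}\le|\varpi'-\varpi|\le e^{-\eps_5d/2}. \]
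This contradicts \eqref{e:res}, because $\eps_5\ll\eps_4$.

So in these windows $X_Q$ has diameter at most $2$, and it has gaps at all scales $r\ge1$. The backward form of ($*$) gives gaps in $\xi$. As at the end of the proof of Proposition \ref{p:free}, this contradicts Proposition \ref{p:gaps}. The dichotomy is proved.

\smallskip
Finally, suppose that one of the lower bounds fails along a sequence. Then $\lambda\to\infty$ by unique continuation, and a limit $\mu$ vanishes over $\omega$. Hence $\mu(\mathcal B)=1$, which contradicts either of the hypotheses involving $\eps$. If $\omega$ meets both diameters, invariance shows that $\mu$ also vanishes over a neighbourhood of both closed wings. By \cite{BZ}, however, the mass of eigenfunctions in any such neighbourhood is bounded below.
\end{proof}

We end by noting what is not proved. The argument is by contradiction and gives no value for $c$. It also leaves open whether an unstable orbit can carry a part of the mass while the rest spreads over the whole table.

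\end{document}
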